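\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill$\blacksquare$\bigbreak}
\newcommand{\eg}{\operatorname{eg}}
\newcommand{\uc}{\operatorname{uc}}
\newcommand{\FF}{\mathcal F}
\newcommand{\step}[2]{\medskip\noindent(#1) {\em #2}\par\medskip\noindent}

\title{Approximating orientable genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that approximating the orientable genus of a graph is equivalent, up to a constant factor in the ratio, to approximating the number of edges that must be deleted to make a graph bipartite. Thus genus can be approximated within $O(\sqrt{\log n})$ in randomized polynomial time; and, by a recent theorem about the second problem, approximating it within any constant factor is NP-hard, even for cubic graphs.
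\end{abstract}

\section{Introduction}

All graphs are finite and simple unless we call them multigraphs, and surfaces are closed. The {\em genus} $\gamma(G)$ of a connected graph $G$ is the least genus of an orientable surface in which $G$ embeds. Its {\em Euler genus} $\eg(G)$ is the least value of $2-\chi(\Sigma)$ over all connected surfaces $\Sigma$, orientable or not, in which it embeds. For other graphs we sum over the components. Thus $\eg(G)\le 2\gamma(G)$; but graphs in the projective plane can have arbitrarily large genus.

Computing $\gamma(G)$ is NP-hard~\cite{Th89}, and it has been open how well it can be approximated. For $n$-vertex graphs of bounded degree, Chen, Kanchi and Kanevsky~\cite{CKK} obtained the ratio $O(\sqrt n)$, and Chekuri and Sidiropoulos~\cite{CS} a ratio polynomial in $\gamma(G)$ and $\log n$. Jing and Mohar~\cite{JM} gave an approximation scheme for dense graphs. For Euler genus, Kawarabayashi and Sidiropoulos obtained a ratio polynomial in $\eg(G)$ in general~\cite{KS15}, and a polylogarithmic ratio for bounded degree~\cite{KS19}. None of this gives a polylogarithmic ratio for $\gamma(G)$, even for cubic graphs, and none of it excludes a constant ratio.

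We will see that genus behaves like a problem with no topology in it. Let $\uc(F)$ be the least number of monochromatic edges in a $2$-colouring of the vertices of a graph $F$. Finding such a colouring is the problem {\sc Min UnCut}, about which the following is known.

\begin{thm}\label{known}
{\sc Min UnCut} has a randomized polynomial-time $O(\sqrt{\log n})$-approximation algorithm~\cite{ACMM}. For every constant $C$, it is NP-hard to approximate $\uc(F)$ within a factor $C$~\cite{OAI}.
\end{thm}

The second assertion is from a recent preprint. It was known earlier under the Unique Games Conjecture~\cite{KKMO}.

An {\em $\alpha(n)$-approximation} for genus is a polynomial-time algorithm that embeds each $n$-vertex graph $G$ in an orientable surface of genus at most $\alpha(n)\gamma(G)$. Here $\alpha\ge 1$ is nondecreasing. Our main results are two deterministic reductions, neither of which depends on \ref{known}.

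\begin{thm}\label{upper}
If {\sc Min UnCut} has an $\alpha(n)$-approximation, then genus has an $O(\alpha(3n^2))$-approximation.
\end{thm}

\begin{thm}\label{lower}
If the genus of cubic graphs has an $\alpha(n)$-approximation, then {\sc Min UnCut} has an $O(\alpha(O(n^8)))$-approximation. The same is true for algorithms that only estimate the optimal values.
\end{thm}

Together with \ref{known}, these give:

\begin{thm}\label{cor}
Genus has a randomized $O(\sqrt{\log n})$-approximation. For every constant $C$, it is NP-hard to approximate the genus of a cubic graph within a factor $C$.
\end{thm}

Closing the gap in \ref{cor} is therefore the same task as closing the gap in \ref{known}.

Our starting point is the paper of Robertson and Seymour~\cite{RS} on sums of Kuratowski graphs. To {\em split} a vertex is to replace it by two vertices, sharing out its edges between them; one handle will undo a split. They bound genus by counting the splits needed to put a graph in a given surface, and they bound the splits by counting the pieces that hang on a few vertices and cannot be drawn flat there. We use both steps, with bounds that are linear. A linear count of such pieces (\ref{bridges}) lets us embed $G$ in some surface of Euler genus $O(\gamma(G))$. This surface may be non-orientable, and then we split vertices again, guided by the following.

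\begin{thm}\label{structure}
If a $3$-connected graph $G$ is $2$-cell embedded in a surface of Euler genus $h$, then all its one-sided cycles can be destroyed by $O(h+\gamma(G))$ splits made within the surface.
\end{thm}

Choosing the splits is an instance of {\sc Min UnCut}, and every instance can be simulated in this way.

There are exact formulas for genus in terms of such cuts when the surface is the projective plane (Fiedler, Huneke, Richter and Robertson~\cite{FHRR}) or the Klein bottle (Robertson and Thomas~\cite{RT}). Mohar~\cite{Mo98} treated all non-orientable surfaces, with an additive error depending on the surface. What matters in \ref{structure} is that the dependence on $h$ is linear. The idea of encoding a cut problem by a homology class on a surface appears in~\cite{CEN,GT}.

\section{Drawings and splits}

We discard isolated vertices from subgraphs, and homology is over $\mathbb Z_2$. To {\em find} something means to construct it in polynomial time. For standard facts about embeddings see~\cite{MT}.

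Give each edge $uv$ of $G$ a {\em tile}, a quadrilateral with $uv$ as a diagonal. Two sides of the tile end at $u$ and two at $v$. A {\em drawing} $\Pi$ of $G$ is a partition of all the sides into pairs, called {\em corners}, such that paired sides end at the same vertex of $G$, and the corners at each vertex link the tiles there into one cycle. Gluing paired sides gives a surface $\Sigma$ in which $G$ is $2$-cell embedded, and every $2$-cell embedding arises like this. {\em Turning over} a tile, that is, reflecting it in its edge, gives an equivalent embedding.

The corners are the edges of a bipartite multigraph $R$ in $\Sigma$, the {\em radial graph}. Its vertices are the vertices and the faces of $\Pi$, and its regions are the tiles. We identify a face with its set of corners, so that two drawings can have a face in common. If $G$ has $c$ components and $\Pi$ has $f$ faces, then
$$\eg(\Pi)=2c-|V(G)|+|E(G)|-f.$$

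The drawing induced on a subgraph $H$ is denoted by $\Pi|H$. Its Euler genus is the rank of the intersection form on the cycles of $H$, and so is at most the dimension of the subspace of $H_1(\Sigma)$ that these cycles span. For vertex-disjoint subgraphs $H_i$ we have $\sum_i\eg(\Pi|H_i)\le\eg(\Pi)$.

A {\em switch} replaces two corners $\{a,a'\},\{b,b'\}$ by $\{a,b\},\{a',b'\}$. It changes the number of faces by at most one.

\begin{thm}\label{join}
Let $G'$ be obtained from $G$ by $s$ splits, and let $\Pi'$ be a drawing of $G'$. We can find a drawing of $G$ with Euler genus at most $\eg(\Pi')+2s$ that keeps all but at most $2s$ corners of $\Pi'$, and is orientable if $\Pi'$ is.
\end{thm}
\Proof
To undo a split, switch a corner at one copy of the vertex with a corner at the other. This raises the Euler genus by at most two. If the tiles are oriented coherently, one of the two possible switches preserves this.~\bbox

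In particular, we can {\em join} drawings of edge-disjoint subgraphs into a drawing of their union, taking $s$ at most the sum of their numbers of shared vertices.

\begin{thm}\label{repair}
Let $\Pi,\Pi'$ be drawings of $G$, and let $P$ be a set of corners of $\Pi$, at most $s$ of which are not corners of $\Pi'$. We can find a drawing of $G$ that includes $P$ and has Euler genus at most $\eg(\Pi')+2s$.
\end{thm}
\Proof
Create a missing corner of $P$ by a switch; no member of $P$ is lost. The tiles at that vertex may now form two cycles. If so, each of them has a corner outside $P$, because in $\Pi$ there is only one cycle, and switching two such corners restores a single cycle. Repeat this at most $s$ times.~\bbox

Let $\Pi$ be a drawing of $G$ and let $H$ be a subgraph. A face of $\Pi$ is {\em outer} if it is incident with an edge not in $H$. The other faces of $\Pi$ are faces of $\Pi|H$, and the remaining faces of $\Pi|H$ are its {\em holes}. Each corner of a hole comes from a run of consecutive corners of outer faces at a vertex of $H$.

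\begin{thm}\label{holes}
Let $\delta=\eg(\Pi)-\eg(\Pi|H)$.
\begin{itemize}
\item If $\Pi'$ is a drawing of $H$ in which every hole is a face, we can find a drawing of $G$ with Euler genus $\eg(\Pi')+\delta$. Its faces are the outer faces of $\Pi$ and the faces of $\Pi'$ other than the holes.
\item Every drawing of $G$ that has all the outer faces of $\Pi$ as faces has Euler genus at least $\delta$.
\end{itemize}
\end{thm}
\Proof
Put each run of deleted tiles back in its corner, and use $\Pi$ at vertices outside $H$. This replaces the holes by the outer faces, so the change in Euler genus does not depend on $\Pi'$. Taking $\Pi'=\Pi|H$ shows that it equals $\delta$. A drawing as in the second bullet is obtained in this way from its restriction to $H$.~\bbox

\section{Bridges and divisions}

Let $Y\subseteq V(H)$. A {\em $Y$-bridge} of $H$ is either an edge with both ends in $Y$, or a component of $H\setminus Y$ together with all edges from it to $Y$. Its vertices in $Y$ are its {\em attachments}. As in~\cite{RS}, it is {\em flat} if it embeds in a closed disc with its attachments on the boundary. We call it {\em trivial} if it is flat and has at most two attachments.

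The junctions of~\cite{RS} are essentially large families of nontrivial bridges with common attachments. Here is the linear count of such bridges. (Compare Archdeacon's bound~\cite{Arch} for the union of two graphs.)

\begin{thm}\label{bridges}
Let $Y\subseteq V(H)$ and $g=\eg(H)$. The number of nontrivial $Y$-bridges, the sum of their numbers of attachments, and the sum of their Euler genera are all $O(|Y|+g)$. The trivial $Y$-bridges have $O(|Y|+g)$ different nonempty sets of attachments.
\end{thm}
\Proof
Embed $H$ in a connected surface of Euler genus $g$. For a multigraph in this surface, a {\em monogon} or {\em digon} is a disc region bounded by one loop or by two distinct edges, respectively. If there are $p$ vertices and no such regions, Euler's formula allows at most $3(p+g)$ edges. This implies the last assertion.

\step{1}{There are $O(|Y|+g)$ nontrivial bridges, with $O(|Y|+g)$ attachments in total.}
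Suppose that $t$ bridges have at least three attachments, and $a$ attachments in total. Contracting their interiors gives a simple bipartite graph, so $3t\le a\le 2(|Y|+t+g)$. This bounds $t$ and $a$.

A nontrivial bridge with at most one attachment includes a nonplanar block of $H$. Euler genus is additive over blocks~\cite{SB}, so there are at most $g$ of these.

In each nontrivial bridge with two attachments, choose a path between the attachments, and view these paths as the edges of a multigraph on $Y$. We may assume there are at least three. None of them has digons on both sides, since its bridge would be confined to the union of the two digons and would be flat. So deleting one edge from each digon keeps at least half the edges and leaves no digon. Hence there are at most $6(|Y|+g)$ such bridges, and (1) holds.

\medskip
Now keep only the nontrivial bridges, and contract a spanning tree of the interior of each, retaining loops and parallel edges. While there is a monogon or digon, delete one of its edges. The two edges of a digon belong to the same bridge, so none of this changes the Euler genus of the drawing induced on any bridge. By (1), $O(|Y|+g)$ edges remain. The Euler genus of a drawing is at most its number of edges, and \ref{bridges} follows.~\bbox

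A {\em $q$-division} of $H$ is a set of edge-disjoint subgraphs with union $H$, called {\em parts}, each with Euler genus at most $q$ and with at most $q$ vertices shared with other parts. Let $X$ be the set of shared vertices; then every $X$-bridge lies in one part.

The {\em skeleton} $I$ of the division is the following bipartite graph. Start with $X$. For each part, and each set $A$ that is the set of attachments of some $X$-bridge in that part, add a vertex with neighbour set $A$. This vertex {\em represents} the union of the bridges of that part with attachment set $A$. Since $I$ is a minor of a subdivision of $H$, we have $\eg(I)\le \eg(H)$. With $m$ parts, $I$ has $O_q(m)$ vertices and edges.

We need three published results.
\begin{itemize}
\item A $p$-vertex graph of Euler genus $g$ can be made planar by deleting $O(\sqrt{pg})$ vertices~\cite{DV}.
\item From a $p$-vertex planar graph one can delete $O(p/\sqrt s)$ vertices so that every component has at most $s$ vertices~\cite{LT}.
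\item For each fixed surface, one can find an embedding of a given graph in it, or decide that none exists, in linear time~\cite{Mo99}.
\end{itemize}

\begin{thm}\label{divide}
Fix $q\ge 1$ and $\varepsilon>0$. Given a $q$-division of $H$ with $m$ parts, we can find a drawing of $H$ with Euler genus at most $\varepsilon m+O_{q,\varepsilon}(\eg(H))$.
\end{thm}
\Proof
Let $\eta>0$ be small in terms of $q$ and $\varepsilon$.

\step{1}{There exists $r$, depending only on $\eta$, such that every graph $J$ with more than $r\eg(J)$ vertices has a nonempty set $U$ of at most $r$ vertices with at most $\eta|U|$ neighbours outside $U$.}
Let $s$ be large, $r=2s$ and $p=|V(J)|$. By the first two results above, there is a set $Y$ of $O(p/\sqrt s)$ vertices such that every component of $J\setminus Y$ has at most $s$ vertices.

We partition $V(J)\setminus Y$ as follows. A component whose bridge is nontrivial forms a set on its own. The other components are sorted by their neighbour sets, and those of each sort are bundled into sets of size between $s$ and $2s$, with at most one smaller set left over. By \ref{bridges}, the numbers of neighbours of all these sets sum to $O(|Y|+\eg(J)+p/s)=O(p/\sqrt s)$. For large $s$ this is at most $\eta p/2$, while the sets cover at least $p/2$ vertices. One of them therefore satisfies (1).

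\medskip
Let $I$ be the skeleton and $g=\eg(H)$. Search exhaustively for a set $U$ as in (1) in $I$, mark its neighbours, delete $U$ and its neighbours, and repeat. When no such set exists, at most $rg$ vertices remain; mark these too. At most $\eta|V(I)|+rg$ vertices are marked, and deleting them from $I$ leaves components with at most $r$ vertices.

Let $Y$ consist of the members of $X$ that are marked or have a marked neighbour in $I$. Then $|Y|\le q(\eta|V(I)|+rg)$. Each $Y$-bridge of $H$ lies in the union of the subgraphs represented by at most $r$ vertices of $I$, and so has Euler genus at most $3qr$ by \ref{join}. Hence we can find a drawing of minimum Euler genus for each nontrivial $Y$-bridge. The trivial bridges with a given set of attachments together form a planar graph. Join all these drawings. By \ref{join} and \ref{bridges} the result has Euler genus $O(|Y|+g)$, as required.~\bbox

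The next lemma supplies divisions. It is in the spirit of the region decompositions of~\cite{AFN}. From now on, {\em distance} is measured in the radial graph $R$ of the drawing called $\Pi$.

\begin{thm}\label{cells}
Let $\Pi$ be a drawing of $G$, let $Z\subseteq V(G)$ and $d\ge 2$, and let $H$ be formed by the edges with both ends within distance $d$ of $Z$. We can find an $O(d)$-division of $H$ with at most $2(|Z|+\eg(\Pi|H))$ parts, such that for each part $A$:
\begin{itemize}
\item $\eg(\Pi|A)\le 4$ and $|V(A)\cap Z|\le 4$;
\item every two vertices of $A$ are at distance $O(d)$; and
\item only $O(d)$ corners of $\Pi|H$ lie between a tile of $A$ and a tile of another part.
\end{itemize}
\end{thm}
\Proof
If a face lies on a shortest path from a vertex of $H$ to $Z$, all its vertices are within distance $d$ of $Z$, and so it is a face of $\Pi|H$. Choose a forest of such shortest paths, and attach the other faces of $\Pi|H$ as leaves. This gives a spanning forest $T$ of the radial graph of $\Pi|H$, rooted at $Z$, with height at most $d+1$.

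In the surface of $\Pi|H$, contract each tree of $T$ to a point. The tiles become disc regions with at most four sides. While some region with at most two sides shares a side with a different region, delete that side. The merged region has no more sides than the second region had, and its tiles meet the same trees. So every region has at most four sides and meets at most four trees. At the end, each component of the surface either has one region, or has only regions with at least three sides. By Euler's formula there are at most $2(|Z|+\eg(\Pi|H))$ regions.

Let each region define a part $A$, consisting of the edges whose tiles it includes. The cycles of $A$ span at most four dimensions in homology, and the first bullet follows. Also $A$ is connected, and its vertices lie in at most four trees, which gives the second. The corners in the third bullet form the mod $2$ boundary of the union of the tiles of $A$. This is an even subgraph with at most four edges outside $T$, so its edges in $T$ lie on at most eight paths to roots. That gives the third bullet. Finally, there is such a corner at every shared vertex of $A$.~\bbox

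\section{Depth}

A drawing of a connected graph is {\em tidy} if its Euler genus is positive and every contractible cycle of its radial graph of length at most four bounds a tile with four distinct sides. Throughout this section, $\Pi$ is a tidy drawing of $G$ in $\Sigma$, with Euler genus $h$.

The {\em depth} of a vertex or face is half the length of a shortest non-contractible closed walk of $R$ through it. Adjacent vertices of $R$ have depths differing by at most one. First we locate the places of small depth.

\begin{thm}\label{thin}
Fix $\ell\ge 1$. We can find $O(h)$ disjoint cycles of $R$, each of length at most $2\ell$, with the following property. Let $Z$ be the set of vertices of $G$ on these cycles, and call a component of their complement in $\Sigma$ a {\em tube} if it is an open annulus. Then every vertex or face of depth at most $\ell$ lies in a tube or within distance $\ell+1$ of $Z$.
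\end{thm}
\Proof
Take a maximal family of disjoint non-contractible cycles of $R$ of length at most $2\ell$. A non-contractible closed walk includes a non-contractible cycle, so everything of depth at most $\ell$ is within distance $\ell$ of a member of the family.

At most $h$ members are one-sided. Cut $\Sigma$ along the whole family. No piece is a disc, unless $\Sigma$ is the projective plane and the family has one member. At most $h$ pieces are M\"obius bands. The pieces with negative Euler characteristic have at most $3h$ boundary components in total.

Keep the cycles that are one-sided or border a piece other than an annulus; if there are none and the family is nonempty, keep any one member. We have kept $O(h)$ cycles. Each of the others lies in a tube, and a path to it from outside that tube meets a kept cycle. This gives \ref{thin}.~\bbox

Next we show that another drawing can disagree with $\Pi$ at large depth only near a few vertices. The argument rests on the familiar fact that an induced non-separating cycle is facial in every plane drawing; see~\cite{Th90} for its use on surfaces.

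\begin{thm}\label{agree}
Let $\FF$ be a set of faces of $\Pi$, each of depth at least four. Let $G'$ be a subgraph of $G$ containing every edge with both ends within distance three of $\FF$, and let $\Pi'$ be a drawing of $G'$. After turning over some tiles of $\Pi'$, we can find a set $Z$ of at most $\eg(\Pi')$ vertices, each incident with a member of $\FF$, such that every member of $\FF$ is a face of $\Pi'$ or is within distance seven of $Z$.
\end{thm}
\Proof
For $f\in\FF$, let $N(f)$ be the union of the boundaries of all faces that share a vertex with $f$. Thus $N(f)\subseteq G'$.

\step{1}{The boundary $C$ of $f$ is an induced cycle, and $N(f)\setminus V(C)$ is connected.}
A face sharing a vertex with $f$ has depth at least two. Since $\Pi$ is tidy, it lies on no $2$-cycle of $R$, and so is bounded by a cycle of $G$.

If $f'\ne f$ shares two vertices $u,v$ with $f$, then the $4$-cycle $u,f,v,f'$ bounds a tile, so $uv$ is an edge of both faces. Consequently $C$ has no chord. The two faces cannot share three vertices, for then they would be bounded by the same triangle and $\Sigma$ would be a sphere. Hence the boundary of each face $f'\neq f$ meeting $C$ becomes a nonempty path when $V(C)$ is deleted. Any two consecutive edges leaving $C$ lie on a common face, so these paths have connected union. Thus (1) holds.

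\medskip
Call $f$ {\em bad} if $C$ does not bound a face of $\Pi'$. If $\eg(\Pi'|N(f))=0$, then $C$ bounds a face of $\Pi'|N(f)$ by (1). Since $N(f)$ contains every edge incident with $V(C)$, it follows that $f$ is not bad.

Choose a maximal set of bad faces pairwise at distance more than six. Their graphs $N(f)$ are disjoint, so there are at most $\eg(\Pi')$ of them. Let $Z$ contain one vertex from each. Every bad face is within distance seven of $Z$.

Finally, if an edge is on two members of $\FF$ that are not bad, their boundary cycles are different and so run along different sides of the edge in $\Pi'$. We can therefore turn over tiles so that each such face has the same corners in $\Pi'$ as in $\Pi$.~\bbox

\begin{thm}\label{sparse}
There is a constant $D_0$ with the following property. Let $Z$ be a set of vertices of depth at least $D_0$, and let $H$ be formed by the edges with both ends within distance eight of $Z$. Then $\eg(\Pi|H)\le |Z|+2\eg(H)$.
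\end{thm}
\Proof
Let $I$ be the skeleton of the division given by \ref{cells}. It has at most $c(|Z|+\eg(\Pi|H))$ edges, for an absolute integer $c\ge 1$. Say that a closed walk of $H$ is {\em small} if it uses edges from at most $4c$ parts.

The vertices of a small walk are within distance $\rho$ of some $z\in Z$, where $\rho$ is an absolute constant. Replace each of its edges by a homotopic two-edge path of $R$, and connect each of its vertices to $z$ by a shortest path. This expresses the walk as a sum of closed walks through $z$ of length at most $2\rho+2$. So if $D_0>\rho+1$, every small walk is null-homologous in $\Sigma$.

Map $I$ continuously into $H$, fixing the shared vertices and sending the star of each other vertex into one of the bridges it represents. Every cycle of $H$ is the sum of small walks and the image of an element of $H_1(I)$. Hence $H_1(I)$ and $H_1(H)$ have the same image in $H_1(\Sigma)$.

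Take a drawing of $I$ with Euler genus at most $\eg(H)$. Its facial walks, with at most $\eg(H)$ further cycles, span $H_1(I)$. Facial walks of length at most $4c$ map to small walks, and there are at most $|E(I)|/(2c)$ others. Therefore
$$\eg(\Pi|H)\le \eg(H)+\tfrac12\bigl(|Z|+\eg(\Pi|H)\bigr),$$
which is the inequality claimed.~\bbox

\section{Finding a surface}

We can now repair the disagreements found in \ref{agree}, at a cost that does not involve $\eg(\Pi)$.

\begin{thm}\label{stitch}
There is a constant $D$ with the following property. Let $\Pi$ be a tidy drawing of $G$, and let $\FF$ be a set of its faces, each of depth at least $D$. Let $G'$ be a subgraph containing every edge with both ends within distance $D$ of $\FF$. Given a drawing $\Pi'$ of $G'$, we can find a drawing of $G'$ with Euler genus $O(\eg(\Pi'))$ in which every member of $\FF$ is a face.
\end{thm}
\Proof
Let $D$ be large and $g'=\eg(\Pi')$. Let $\FF^+$ be the set of faces within distance $D/2$ of $\FF$, and apply \ref{agree} to $\FF^+$, obtaining $Z$. Call a member of $\FF^+$ {\em good} if it is a face of $\Pi'$, and {\em bad} otherwise.

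Let $K$ be formed by the edges with both ends within distance eight of $Z$. Then $K\subseteq G'$, and $K$ includes the boundary of every bad face. We have $|Z|\le g'$, and the vertices in $Z$ have depth at least $D/2-1\ge D_0$. So $\eg(\Pi|K)\le 3g'$ by \ref{sparse}, and \ref{cells} divides $K$ into $O(g')$ parts. Let $A_1,\ldots,A_t$ be those that contain an edge of a bad member of $\FF$.

Let $H$ consist of $K$ and all edges of $G'$ that are not incident with two good faces. Let $B$ be formed by the edges of $H$ in none of $A_1,\ldots,A_t$.

\step{1}{Only $O(g')$ corners of $\Pi|H$ lie between tiles from different members of $A_1,\ldots,A_t,B$.}
Let $v\in V(A_i)$. By \ref{cells}, $v$ is within bounded distance of $\FF$, so all faces at $v$ belong to $\FF^+$. An edge of $H$ at $v$ is thus in $K$ or on a bad face, and in either case is in $K$. So $\Pi|H$ and $\Pi|K$ have the same corners at $v$, and (1) follows from the last bullet of \ref{cells}.

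\medskip
Consider the outer faces and holes defined by $\Pi'$ and $H$. Every outer face is good, by the choice of $H$. Hence each corner of a hole is a corner of both $\Pi'|H$ and $\Pi|H$. Let $P$ consist of the corners of the holes, together with the corners of those members of $\FF$ whose boundary lies in $H$. All members of $P$ are corners of $\Pi|H$.

\step{2}{We can find a drawing of $H$ with Euler genus $O(g')$ that includes $P$.}
Join $\Pi|A_1,\ldots,\Pi|A_t$ and $\Pi'|B$. By (1) and \ref{join}, the result has Euler genus $O(g')$, and joining loses $O(g')$ corners.

A member of $P$ with both tiles in some $A_i$ is a corner of $\Pi|A_i$. A member with both tiles in $B$ belongs to a hole or a good face, and so is a corner of $\Pi'|B$. By (1) there are $O(g')$ other members. Thus only $O(g')$ corners of $P$ are missing, and \ref{repair} gives (2).

\medskip
Extend this drawing to $G'$ by \ref{holes}, applied with $\Pi'$ as the original drawing. This adds at most $g'$ to the Euler genus. A member of $\FF$ with an edge outside $H$ is good, so it is an outer face and is restored. Any other member of $\FF$ is a face of the drawing in (2). It is not a hole, because every hole has a corner into which $\Pi$ places a further edge; so it remains a face. This completes the proof of \ref{stitch}.~\bbox

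Call $G$ {\em reduced} if it is connected and nonplanar, and there is no set $Y$ with $|Y|\le 2$ such that some component of $G\setminus Y$ gives a flat $Y$-bridge. Every drawing of a reduced graph is tidy. Indeed, suppose that a cycle of $R$ of length at most four bounds a disc, and let $Y$ be the set of vertices of $G$ on it. The edges in the disc form flat $Y$-bridges, so there is just one such edge, and it joins two members of $Y$.

The bounds in~\cite{KS15,KS19} are too weak for our purpose, so we prove the following. As in~\cite{CS}, we set aside the locally planar portion of the graph, draw the rest, and put that portion back.

\begin{thm}\label{surface}
Given a reduced graph $G$, we can find a drawing of $G$ with Euler genus $O(\eg(G))$, and hence $O(\gamma(G))$.
\end{thm}
\Proof
Let $g=\eg(G)$. It is enough to show that, from any drawing $\Pi$ with Euler genus $h$, we can find one with Euler genus at most $h/2+O(g)$. For then we start with an arbitrary drawing and repeat until there is no improvement.

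Let $D$ be as in \ref{stitch} and let $\ell=2D+1$. Let $H_0$ be formed by the edges incident with a face of depth less than $D$, and $H_1$ by the edges whose ends both have depth at most $\ell$. Thus $H_0\subseteq H_1$. Outer faces and holes will refer to $\Pi$ and $H_0$; note that outer faces have depth at least $D$.

\step{1}{$\eg(\Pi)-\eg(\Pi|H_0)=O(g)$.}
Apply \ref{stitch} with $G'=G$, with a drawing of Euler genus $g$, and with the set of all faces of depth at least $D$. We obtain a drawing of Euler genus $O(g)$ that has every outer face. Now (1) follows from the second bullet of \ref{holes}.

\step{2}{For each fixed $\varepsilon>0$ we can find a drawing of $H_1$ with Euler genus at most $\varepsilon h+O_\varepsilon(g)$.}
Obtain $Z$ and the tubes from \ref{thin}, and apply \ref{cells} to $Z$ with $d=\ell+1$. Each edge of $H_1$ is in a tube or in one of the resulting parts.

We divide $H_1$ as follows. For each tube take the edges of $H_1$ in it; and for each part from \ref{cells}, take its edges that are in $H_1$ and in no tube. A subgraph of the first kind shares only its $O(\ell)$ vertices on the boundary of the tube, and is planar after $O(\ell)$ splits. A subgraph of the second kind shares only vertices that its part shared before, and at most four vertices of $Z$. So this is an $O(1)$-division with $O(h)$ parts, and \ref{divide} yields (2).

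\medskip
Let $\FF$ be the set of faces of depth at least $D$ incident with a vertex of $H_0$. They have depth at most $D+1$, so \ref{stitch} applies with $G'=H_1$. Taking $\varepsilon$ small enough in (2), we find a drawing $\Pi_1$ of $H_1$ with Euler genus at most $h/2+O(g)$ in which every member of $\FF$ is a face.

Every outer face that meets $H_0$ belongs to $\FF$, and therefore every hole is a face of $\Pi_1|H_0$. By \ref{holes} and (1), $\Pi_1|H_0$ extends to a drawing of $G$ with Euler genus at most $h/2+O(g)$.~\bbox

\section{Orienting the surface}

An {\em orientation} of a drawing $\Pi$ gives each tile one of its two orientations. A corner is a {\em clash} if the orientations of its tiles do not agree across it. Each vertex of $R$ is incident with an even number of clashes, so the clashes form a mod $2$ cycle in $\Sigma$. Reversing a tile adds its boundary to this cycle.

\begin{thm}\label{split}
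Given an orientation of $\Pi$ with $t$ clashes, we can destroy all one-sided cycles by at most $t$ splits within $\Sigma$. Moreover, we can find an orientable drawing of the same graph with genus at most $\eg(\Pi)/2+t$.
\end{thm}
\Proof
At each vertex with a clash, the clashes divide the tiles into runs. Split the vertex into one vertex for each run, pairing the first and last sides of the run. These splits can be made in $\Sigma$, so the Euler genus does not increase, and the new drawing is coherently oriented. Now apply \ref{join}.~\bbox

Both of our reductions depend on the following converse.

\begin{thm}\label{orient}
Let $\Pi$ be a tidy drawing of $G$ with Euler genus $h$. Given an orientable drawing $\Pi'$ of $G$ with genus $\gamma'$, we can find an orientation of $\Pi$ with $O(h+\gamma')$ clashes.
\end{thm}
\Proof
Apply \ref{agree} to $\Pi'$ and the set of all faces of depth at least four, and apply \ref{thin} with $\ell=3$. Let $Z$ be the union of the two vertex sets produced, so $|Z|=O(h+\gamma')$.

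\step{1}{We can find an orientation of $\Pi$ in which both ends of every clash are within distance eight of $Z$.}
Orient the tiles coherently in $\Pi'$. No corner of a face common to $\Pi$ and $\Pi'$ is then a clash. So every clash belongs to a face that lies in a tube or within distance seven of $Z$. Each tube is an annulus, so we may reorient its tiles coherently in $\Pi$. This removes the clashes inside the tubes, and creates new ones only on their boundaries. Hence (1) holds.

\medskip
Let $\Gamma$ be the set of clashes. For each end $x$ of a clash, fix a shortest path $P_x$ of $R$ from $x$ to $Z$. For $e=xy\in\Gamma$, let $W_e$ be the chain $P_x+e+P_y$; it has at most $17$ edges. Since $\Gamma$ has even degrees, $\Gamma=\sum_{e\in\Gamma}W_e$.

Each $W_e$ defines a class in the relative homology group $H_1(\Sigma,Z)$, whose dimension is at most $h+|Z|$. By linear algebra we can find at most $h+|Z|$ of the chains $W_e$ whose sum $\Gamma'$ has the same class as $\Gamma$. Since $Z$ is finite, this means that $\Gamma+\Gamma'$ is the boundary of a set of tiles. After reversing these tiles, the set of clashes is $\Gamma'$, and $|\Gamma'|\le 17(h+|Z|)$.~\bbox

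Every drawing of a $3$-connected graph with positive Euler genus is tidy. To check this, let a cycle of $R$ of length at most four bound a disc. The closed complement of the disc includes a cycle of $G$, and so has a vertex of $G$ in its interior. By $3$-connectivity the disc does not, and hence it is a single tile. Thus \ref{split} and \ref{orient} imply \ref{structure}.

We come to \ref{upper}, and state it again:

\begin{thm}\label{upper2}
If {\sc Min UnCut} has an $\alpha(n)$-approximation, then genus has an $O(\alpha(3n^2))$-approximation.
\end{thm}
\Proof
We may assume that $G$ is connected and nonplanar. Suppose that $|Y|\le 2$ and some component of $G\setminus Y$ gives a flat bridge. Delete that component, and if the bridge has two attachments, make them adjacent. The new graph is a minor of $G$, and any embedding of it yields an embedding of $G$ in the same surface. So we may assume that $G$ is reduced.

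By \ref{surface}, find a drawing $\Pi$ with $\eg(\Pi)=O(\gamma(G))$. Let $t$ be the least number of clashes in an orientation of $\Pi$. By \ref{orient}, $t=O(\gamma(G))$.

Fix any orientation of $\Pi$, and make a graph $F$ as follows. Take a vertex for each tile. For each corner, join its two tiles by a new path, of length three if the corner is a clash and of length two otherwise. Then $F$ has at most $5|E(G)|\le 3n^2$ vertices.

A $2$-colouring of the tiles tells us which tiles to reverse. It extends to the path of a corner with no monochromatic edge if and only if that corner is not a clash afterwards; otherwise it extends with exactly one. So $\uc(F)=t$, and the assumed algorithm yields an orientation with at most $\alpha(3n^2)t$ clashes. An application of \ref{split} finishes the proof.~\bbox

\section{From cuts to genus}

It remains to simulate an arbitrary instance of {\sc Min UnCut}.

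\begin{thm}\label{gadget}
There is a constant $c$ with the following property. Given a connected non-bipartite graph $F$ with $m$ edges, we can find an integer $L$ and a cubic graph $G^*$ with $O(m^4)$ vertices such that:
\begin{itemize}
\item $\gamma(G^*)\le 2L\uc(F)$; and
\item from any orientable drawing of $G^*$ with genus $\gamma'$, we can find a $2$-colouring of $F$ with at most $2c\gamma'/L$ monochromatic edges.
\end{itemize}
\end{thm}
\Proof
Let $c\ge 2$ be an integer such that \ref{orient} gives at most $c(h+\gamma')$ clashes, and let $L=2cm$.

For each $u\in V(F)$, let $Q_u$ be the Cartesian product of a cycle of length $L\deg(u)$ and a path with $Lm$ vertices. The copies of the cycle are its {\em rings}, and the copies of the path are its {\em columns}. Draw $Q_u$ in an oriented disc, with an end ring on the boundary. Divide this ring into intervals of $L$ vertices, one for each edge of $F$ at $u$.

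For each $uv\in E(F)$, attach a band between the two corresponding intervals, in such a way that the orientations of the two discs disagree across it. Draw $L$ disjoint edges along the band, matching the two intervals, and call them {\em links}. Let $G$ be the resulting graph. Capping the boundary components gives a non-orientable drawing $\Pi$ of $G$ with Euler genus at most $m$.

Each $Q_u$ is $3$-connected and $L\ge 3$, so $G$ is $3$-connected and $\Pi$ is tidy. Obtain the cubic graph $G^*$ by replacing each vertex of $G$ by a small cycle in the surface. It has $O(m^4)$ vertices, and has $G$ as a minor.

\step{1}{$\gamma(G^*)\le m+L\uc(F)$.}
Take an optimal colouring of $F$, and remove the bands of the monochromatic edges. Reversing the discs of one colour orients the remaining discs and bands coherently. So, after deleting $L\uc(F)$ links, $G^*$ has genus at most $m$. Each link can be restored with one handle, and (1) follows.

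\medskip
Since $\uc(F)\ge 1$, this gives the first bullet. Now take an orientable drawing of $G^*$ with genus $\gamma'$. It yields one of $G$ with genus at most $\gamma'$. By \ref{orient} we find an orientation of $\Pi$ with $t\le c(m+\gamma')$ clashes.

\step{2}{We can find a $2$-colouring of $F$ with at most $t/L$ monochromatic edges.}
If $t\ge Lm$, any colouring will do. Otherwise let $X$ be the set of vertices of $G$ incident with a clash. Then $|X|\le t<Lm$, so in each $Q_u$ we can choose a ring disjoint from $X$.

At a vertex of $Q_u\setminus X$, all the tiles are oriented coherently. Give the vertex the sign $+$ or $-$, according as they agree with the disc of $u$ or not. In $G\setminus X$, the ends of a link have opposite signs, and the ends of any other edge have equal signs. Colour $u$ with the sign of its chosen ring.

Each link, together with the two columns at its ends, forms a path, and these $Lm$ paths are pairwise disjoint. If $uv$ is monochromatic, then each of its $L$ paths meets both chosen rings and uses exactly one link, and so must meet $X$. Hence at most $|X|/L$ edges are monochromatic, which is (2).

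\medskip
Let this colouring have $s$ monochromatic edges. Then $s\le c(m+\gamma')/L=1/2+c\gamma'/L$. Since $s\ge 1$, it follows that $s\le 2c\gamma'/L$, and the second bullet holds.~\bbox

From this we obtain \ref{lower}, which says:

\begin{thm}\label{lower2}
If the genus of cubic graphs has an $\alpha(n)$-approximation, then {\sc Min UnCut} has an $O(\alpha(O(n^8)))$-approximation. The same is true for algorithms that only estimate the optimal values.
\end{thm}
\Proof
Treat each component of the input separately, and colour the bipartite ones properly. For any other component $F$, construct $G^*$ as in \ref{gadget}. It has $N=O(n^8)$ vertices, and
$$\frac{L\uc(F)}{2c}\le\gamma(G^*)\le 2L\uc(F).$$
This gives the assertion about values. Moreover, an embedding of $G^*$ with genus at most $\alpha(N)\gamma(G^*)$ yields a colouring of $F$ with at most $4c\,\alpha(N)\uc(F)$ monochromatic edges.~\bbox

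\end{document}
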